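\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Ha}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathfrak B}
\newcommand{\g}{\mathfrak g}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\ot}{\otimes}
\newcommand{\di}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fin}{\mathcal F_{\mathrm{fin}}(\Phi)}
\newcommand{\Ext}{\mathcal F_{\mathrm{Ext}}}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\eop}{\quad$\blacksquare$\medskip}
\newcommand{\rem}[1]{\medskip\noindent{\it Remark\/} #1. }
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\begin{document}

\begin{center}
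\LARGE\bf Field Operators of Meixner Type:\\[2mm] the Complete List
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{center}\bf Abstract\end{center}
\begin{small}\noindent
We determine the spectral measures of all commutative Jacobi fields which, like the Gamma field, consist of a creation operator, a one-particle neutral operator, the usual annihilation operator, and an operator merging two particles into one. The coefficients are arbitrary multilinear maps on a space of finite or infinite dimension. Neither locality nor independence of values is assumed. The only analytic condition is that each field variable has an exponential moment; without it the operators do not determine the measure. Every such field is an independent sum of a Gaussian field, a Poisson field, binomial fields, Wishart fields, and a white noise with Hilbert space fibres of Pascal, Gamma, or Meixner type. All these sums occur. This describes the orthogonality measures, with exponential moments, of Sheffer sequences in infinite dimensions. In finite dimensions it solves Letac's problem: every natural exponential family with quadratic variance function is an affine image of a product of simple quadratic families and Wishart families.
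\end{small}

\tableofcontents

\section{Introduction}

The Gamma white noise has a remarkably simple Jacobi field. Continuing \cite{KSSU}, Kondratiev and Lytvynov \cite[Theorem~1]{KL} showed that the smeared operators $\di_x^\dag+2\di_x^\dag\di_x+1+\di_x+\di_x^\dag\di_x\di_x$ are commuting selfadjoint operators in an extended Fock space, and that their spectral measure is the Gamma measure. The result was carried over to the Pascal and Meixner noises in \cite{Ly} and to L\'evy noises in \cite{BLM}. The Meixner class has also been characterized among the noises with independent values, see \cite{BLR} and the references there. In these works the coefficients of the operators are built from pointwise multiplication of test functions.

We allow arbitrary coefficients. Let $\Phi$ be a real vector space with a scalar product, a bilinear product $\circ$, and a trilinear product $\{\cdot\cdot\cdot\}$ symmetric in its outer arguments. On the algebraic symmetric Fock space $\Fin$, with vacuum $\Omega$, put $a(\xi)=a^+(\xi)+a^0(\xi)+a^-(\xi)$, where
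\begin{equation}\label{field}
\begin{gathered}
a^+(\xi)\varphi^{\ot n}=\xi\ho\varphi^{\ot n},\qquad
a^0(\xi)\varphi^{\ot n}=n(\varphi\circ\xi)\ho\varphi^{\ot(n-1)},\\
a^-(\xi)\varphi^{\ot n}=n(\xi,\varphi)\varphi^{\ot(n-1)}+n(n-1)\{\varphi\xi\varphi\}\ho\varphi^{\ot(n-2)}.
\end{gathered}
\end{equation}
The centered Gamma field is the case $\varphi\circ\xi=2\varphi\xi$, $\{\varphi\xi\varphi\}=\xi\varphi^2$. We ask which measures arise from commuting Hermitian families \eqref{field}.

This question has two other forms. The first is to describe the orthogonal Sheffer sequences on a space of distributions. It was left open in \cite{FKLO}; see \cite{AL} for Sheffer sequences over a general vector space. The second, for $\dim\Phi<\infty$, is Letac's problem \cite{Letac} of classifying the natural exponential families whose variance is a quadratic polynomial in the mean. Dimension one is due to Meixner \cite{Meixner} and Morris \cite{Morris}. Casalis settled the homogeneous case \cite{Ca91}, which gives the Wishart families, and the \emph{simple} case \cite{Ca96}, in which the quadratic part is a multiple of $m\ot m$. Related characterizations of Wishart laws by Euclidean Jordan algebras are in \cite{LW} and, recently, \cite{CDS}. As far as we know, the general problem was open even in finite dimensions.

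In Sect.~1, we show that the three forms of the question are equivalent; in finite dimensions this is essentially known \cite{Pommeret}. We also extend the loop formula and the Fourier transform of \cite{KL} to all fields \eqref{field}. In Sect.~2, we list the standard fields and state the main result, Theorem~\ref{main}: every field in question is an independent sum of standard ones.

The main step is taken in Sect.~3. The discriminant $\lambda^2-4\eta$ of a one-dimensional variance function $1+\lambda m+\eta m^2$ becomes a symmetric tensor $\Delta$ of order four. We prove that the field splits into a part with zero triple product, a part of rank one, and a part on which $\Delta=0$. The guiding idea is the classical rigidity of the second prolongation of an irreducible linear Lie algebra (Cartan; Kobayashi and Nagano \cite{KN}). That theory is finite-dimensional, and we give a direct argument instead.

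In Sects.~4 and~5, we identify the three parts. This extends \cite{Ca96} and \cite{Ca91} to infinite dimensions and to continuous families of fibres. The commutative algebras in Sect.~4 are analogs of those in the Hassett--Tschinkel correspondence \cite{HT}, and the bounded elements in Sect.~5 are borrowed from the theory of Hilbert algebras.

\section{Meixner fields and their extended Fock space}

Let $\Ha$ be a real separable Hilbert space. A \emph{field} over $\Ha$ is a linear isometry $X$ from $\Ha$ into the centered square integrable variables on a probability space. Its law is given by $\phi(\xi)=\E e^{iX(\xi)}$. We identify two fields if a unitary operator carries one law into the other. A dense subspace $\Phi\subset\Ha$ is \emph{admissible} if, for each $\xi\in\Phi$, there is $\delta>0$ with $\E e^{\delta|X(\xi)|}<\infty$.

We use two standard facts repeatedly. First, a characteristic function that is analytic near zero comes from a law with an exponential moment, and is real analytic on $\R$. Second, commuting Hermitian operators on a common invariant dense domain of analytic vectors have commuting selfadjoint closures (Nelson's theorem, see \cite[Ch.~5]{BK}).

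Fix an admissible $\Phi$. Power series on $\Phi$ are formal unless convergence is asserted, and $\di_w$ is the derivative in direction $w$. Let $K(\theta)=\log\E e^{X(\theta)}$, and let $\kappa_n$ be the cumulants. Define $I\varphi^{\ot n}$ as the component of $X(\varphi)^n$ orthogonal to all polynomials of degree $<n$ in the variables $X(\xi)$, $\xi\in\Phi$. Put $\mathcal G(\varphi)=\sum_nI\varphi^{\ot n}/n!$. Given two products as above, write
\begin{gather*}
L(a)x=a\circ x,\qquad Q(a,c)x=\{axc\},\qquad D(a,b)x=\{abx\},\\
Q(a)=Q(a,a),\qquad V(m)=1+L(m)+Q(m).
\end{gather*}

\begin{prop}\label{equiv}
The following conditions are equivalent.

{\rm(i)} The orthogonal polynomials form a Sheffer sequence: $\mathcal G(\varphi)=\exp[X(\psi(\varphi))-k(\varphi)]$ for a $\Phi$-valued series $\psi(\varphi)=\varphi+\cdots$ and a scalar series $k$.

{\rm(ii)} For some products on $\Phi$, we have $X(\xi)If=Ia(\xi)f$ for $\xi\in\Phi$, $f\in\Fin$.

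{\rm(iii)} For some products on $\Phi$ and some $\Phi$-valued series $m(\theta)$,
\begin{equation}\label{var}
\di_\xi K(\theta)=(m(\theta),\xi),\qquad \di_\xi m(\theta)=V(m(\theta))\xi,\qquad \xi\in\Phi.
\end{equation}
The products in {\rm(ii)} and {\rm(iii)} are the same.
\end{prop}

\pf Condition (ii) can be written as
\begin{equation}\label{rec}
\di_{V(\varphi)\xi}\,\mathcal G(\varphi)=\big(X(\xi)-(\varphi,\xi)\big)\mathcal G(\varphi).
\end{equation}
Substituting $\xi=V(\varphi)^{-1}\varphi$ and integrating along rays, we get (i).

Assume (i). From $\E\mathcal G=1$ and $\E[\mathcal GX(\xi)]=(\varphi,\xi)$ we get $k=K\circ\psi$ and $K'(\psi(\varphi))\xi=(\varphi,\xi)$. Put $m=\psi^{-1}$. Then
$$\big(\psi'(\varphi)^{-1}\xi,\eta\big)=K''(\psi(\varphi))(\xi,\eta)=\E[\mathcal G(\varphi)X(\xi)X(\eta)]-(\varphi,\xi)(\varphi,\eta).$$
By orthogonality the right side has degree at most two in $\varphi$. This gives (iii).

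Assume (iii) and put $\psi=m^{-1}$. The series $\exp[X(\psi)-K(\psi)]$ satisfies \eqref{rec} and has expectation $1$. So its terms of positive degree are centered, and multiplication by $X(\xi)$ lowers their index by at most one. Hence its term of degree $n$ is orthogonal to the polynomials of degree $<n$. The series therefore equals $\mathcal G$, and (ii) follows.\eop

If these conditions hold, we call $X$ a \emph{Meixner field} and $\Phi$ a \emph{domain} of $X$. Taking $\xi=\theta$ in \eqref{var} shows that $m$ is computed recursively from the products. Hence a dense subspace of a domain that is stable under both products is again a domain.

Let $\g$ be the Lie algebra of the operators $A$ on $\Phi$ that have an adjoint $A^*\colon\Phi\to\Phi$ and satisfy
$$A\{xyz\}=\{Ax,y,z\}-\{x,A^*y,z\}+\{x,y,Az\}.$$
Put $R(a,c;b,d)=(\{abc\},d)$.

\begin{lem}\label{alg}
For a Meixner field, $(a\circ b,c)=\kappa_3(a,b,c)$ and
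\begin{equation}\label{k4}
\big(b\circ(a\circ c)+2\{abc\},d\big)=\kappa_4(a,b,c,d).
\end{equation}
The form $R$ is symmetric in $a,c$, in $b,d$, and under the exchange of the two pairs. All the operators $L(a)$ and $D(a,b)$ belong to $\g$, and $D(a,b)^*=D(b,a)$.
\end{lem}

\pf By \eqref{var},
$$K'''(\theta)(\xi,\eta,\zeta)=\big(L(w)\eta+2Q(m,w)\eta,\zeta\big),\qquad w=V(m)\xi.$$
This is symmetric in $\xi,\eta,\zeta$, and we may take $m$ as the independent variable. The terms of degree $0$ and $1$ give the formulas for $\kappa_3$ and $\kappa_4$. These imply the symmetries of $R$ and the formula for $D(a,b)^*$. The terms of degree $2$ and $3$ show that
\begin{equation}\label{deg23}
R(m,m;\xi,\eta\circ\zeta)+2R(m,m\circ\xi;\eta,\zeta)\quad\text{and}\quad R(m,Q(m)\xi;\eta,\zeta)
\end{equation}
are symmetric in $\xi,\eta,\zeta$. An operator $A$ belongs to $\g$ exactly when
$$W_A=R(Aa,c;b,d)+R(a,Ac;b,d)-R(a,c;A^*b,d)-R(a,c;b,A^*d)$$
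vanishes identically.

Let $A=L(\xi)$. Add and subtract $R(a,c;\xi,b\circ d)$. The first expression in \eqref{deg23} then shows that $W_A$ is symmetric in $\xi,b,d$. It also changes sign when $(a,c)$ and $(b,d)$ are exchanged. So it is symmetric in all five arguments, and hence zero.

Let $A=D(u,v)$, and put $E(u|a,c;v|b,d)=(\{avc\},\{bud\})$. This form is unchanged when its two triples of arguments are exchanged. Adding and subtracting it, we get
\begin{align*}
W_A={}&\big[E(c|u,a;v|b,d)+E(a|u,c;v|b,d)+E(u|a,c;v|b,d)\big]\\
&-\big[E(u|a,c;v|b,d)+E(u|a,c;d|v,b)+E(u|a,c;b|v,d)\big].
\end{align*}
By the second expression in \eqref{deg23}, symmetrizing $E$ in one triple makes it symmetric in the other. So each bracket is three times the symmetrization of $E$ in both triples, and $W_A=0$.\eop

The inclusion $D(a,b)\in\g$ says that $\Phi$ is a Jordan triple system. We recall some standard consequences \cite{Loos}. For fixed $y$, the product $(x,z)\mapsto\{xyz\}$ is power associative. Put $a^{[2k+1]}=D(a,a)^ka$. Then, for odd $i,j,l$,
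\begin{equation}\label{powers}
\begin{gathered}
\{a^{[i]}a^{[j]}a^{[l]}\}=a^{[i+j+l]},\quad Q(a^{[i]})=Q(a)^i,\quad D(a^{[i]},a^{[j]})=D(a^{[i+j-1]},a),\\
2D(x,y)^2=Q(x)Q(y)+D(Q(x)y,y).
\end{gathered}
\end{equation}

\begin{thm}\label{fock}
Let $X$ be a Meixner field. The form on $\Fin$ for which different particle numbers are orthogonal and
\begin{equation}\label{loop}
(\varphi^{\ot n},\psi^{\ot n})_{\rm Ext}=n!\sum_{\pi\in S_n}\ \prod_{\text{\rm cycles $\varkappa$ of }\pi}\big(D(\varphi,\psi)^{|\varkappa|-1}\varphi,\psi\big)
\end{equation}
is nonnegative. The map $I$ extends to a unitary operator from the corresponding Hilbert space $\Ext$ onto the $L^2$-space generated by $X$. The closures of the $a(\xi)$ are commuting selfadjoint operators, and $I$ carries them into multiplication by $X(\xi)$.

Conversely, let a family \eqref{field} be Hermitian and commutative for a nonnegative form on $\Fin$ that extends the scalar products of $\R$ and $\Phi$ and makes different particle numbers orthogonal. If $\Omega$ is an analytic vector of each $a(\xi)$, then the family comes from a Meixner field in this way.
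\end{thm}

\pf By (ii) and orthogonality, $a^-(\xi)$ is adjoint to $a^+(\xi)$ for the form $\E[If\,Ig]$. Write $\log\E[\mathcal G(\varphi)\mathcal G(\psi)]=\sum_{n\ge1} k_n$, where $k_n$ has bidegree $(n,n)$. Adjointness, applied with $\xi=\psi$, gives $k_1=(\varphi,\psi)$ and $nk_n=\di_{Q(\varphi)\psi}k_{n-1}$, the derivative being taken in $\varphi$. By power associativity,
\begin{equation}\label{kernel}
\E[\mathcal G(\varphi)\mathcal G(\psi)]=\exp\sum_{n\ge1}\frac1n\big(D(\varphi,\psi)^{n-1}\varphi,\psi\big).
\end{equation}
This is the generating function of \eqref{loop}. By admissibility, the polynomials are dense in $L^2$ and are analytic vectors for multiplication by $X(\xi)$. The first part follows.

For the converse, each $f\in\Fin$ equals $q\Omega$ for a polynomial $q$ in the field operators. Since $\|a(\xi)^nf\|^2=(a(\xi)^{2n}\Omega,q^2\Omega)$, the vector $f$ is analytic. Nelson's theorem and the spectral theorem give a field $X$ for which $\Phi$ is admissible. The vector $\varphi^{\ot n}$ differs from $a(\varphi)^n\Omega$ by terms of lower degree and is orthogonal to all such terms. So (ii) holds.\eop

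\rem1 For a probability measure on the dual of a nuclear space $\Phi$, take $X(\xi)=\la\cdot,\xi\ra-\E\la\cdot,\xi\ra$ and use the covariance as the scalar product. Admissibility follows from analyticity of the Laplace transform at zero, which is Condition~1 in \cite{KL}. A degenerate covariance causes no difficulty, since the cumulant formulas of Lemma~\ref{alg} show that the products descend to the quotient by the null vectors.

\section{Standard fields and the classification theorem}

We describe each standard field by $K$, up to the linear term that centers it. Each space carries the covariance scalar product. For a general vector $\xi$, the formulas are to be read at $i\xi$. Below, $G$ is a separable Hilbert space and $(Y,\rho)$ is a standard $\sigma$-finite measure space. Either may be trivial unless the contrary is stated.

\medskip\noindent(G) \emph{Gaussian field}: $K(g)=\frac12\|g\|^2$ on $G$.

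\medskip\noindent(P) \emph{Poisson field}: $K(f)=\int(e^f-1-f)\,d\rho$ on $L^2(\rho)$.

\medskip\noindent(B) \emph{Binomial field}: $K(f)=N\log\int e^f\,d\rho$ on $L^2(\rho)\ominus\R$, where $\rho(Y)=1$ and $N\in\N$.

\medskip\noindent(W) \emph{Wishart field}: $K(x)=p\sum_{n\ge2}\tr(x^n)/n$. Here $x$ runs through a simple Euclidean Jordan algebra of rank $r\ge2$ with Peirce constant $d$, and
\begin{equation}\label{wallach}
p\in\Big\{\frac d2,\,d,\,\dots,\,\frac{(r-1)d}2\Big\}\cup\Big]\frac{(r-1)d}2,\infty\Big[.
\end{equation}
By Gindikin's theorem \cite[Theorem~VII.3.1]{FK}, these are exactly the $p>0$ for which $e^K$ is a Laplace transform near zero. We also admit $r=\infty$. Then $x$ runs through the Hermitian Hilbert--Schmidt matrices over $\R$, $\C$, or $\mathbb H$ (so $d=1,2,4$), and $p\in\frac d2\N$.

\medskip
For the last type we need three \emph{elementary fields}. They are given by $K=-\log F$, where $f\in L^2(\rho)$, $g\in G$, $s\in\R$, $\gamma$ is a real constant, and
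\begin{align}
F(f)&=1-\int(e^f-1)\,d\rho,&&0<\rho(Y)<\infty,\label{pascal}\\
F(s,g,f)&=1-s-\tfrac12\|g\|^2-\int(e^f-1-f)\,d\rho,\label{gamma}\\
F(s,f)&=(1+\rho(Y))(\cos s-\gamma\sin s)-\int e^f\,d\rho,&&\rho(Y)<\infty.\label{meixner}
\end{align}
These fields are infinitely divisible. For \eqref{pascal} and \eqref{gamma}, $F^{-p}$ corresponds to a L\'evy field evaluated at an independent Gamma time. For \eqref{meixner}, expand $F^{-p}$ in powers of $\int e^f\,d\rho$ and use that $(\cos s-\gamma\sin s)^{-q}$ is the Laplace transform of a Meixner law for every $q>0$. In particular, after centering, $|K(i\xi)|\le\frac12\|\xi\|^2$.

\medskip\noindent(N) \emph{Meixner noise}:
$$K(\xi)=\int_ZK_z(\xi_z)\,d\sigma(z)\qquad\text{on }\int_Z^\oplus\Ha_z\,d\sigma(z).$$
Here $(Z,\sigma)$ is a standard $\sigma$-finite measure space, atoms allowed, and $K_z$ is a centered elementary field over $\Ha_z$. The family must be measurable in the following sense: $z\mapsto K_z(i\xi_z)$ is measurable for every measurable section $\xi$, and countably many measurable sections span a domain of $K_z$ for a.e.\ $z$.

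\begin{thm}\label{main}
A field $X$ over $\Ha$ is a Meixner field for some domain if and only if $\Ha$ is the orthogonal sum of at most countably many closed subspaces on which the restrictions of $X$ are independent standard fields. Each of the types {\rm(G)}, {\rm(P)}, {\rm(N)} is needed at most once.
\end{thm}

\begin{cor}
A natural exponential family on $\R^n$ has a variance function of degree at most two if and only if it is an affine image of a product of simple quadratic families and Wishart families on symmetric cones.
\end{cor}

Indeed, choose a member of the family with parameter in the interior of the natural domain, center it, and use its covariance as the scalar product. The hypothesis becomes (iii). In finite dimensions $Z$ is finite, so (N) is a finite sum of fields $-p\log F$. We verify below that these fields, and also (G), (P), (B), have $Q(m)$ proportional to $m\ot m$. The converse is clear.

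\rem2 The field of \cite{KL} is (N) with $Z=\R^d$ and $F(s)=1-s$. The noises of \cite{Ly} also have $\Ha_z=\R$. Larger fibres give dependent values, even on a space of distributions. For example, take $Z=Y=\R$, $\sigma$ the Lebesgue measure, $\rho$ a Gaussian measure, and $F$ as in \eqref{pascal}. With $\la f\ra(z)=\int f(z,y)\,d\rho(y)$, the products are
$$f\circ g=fg+\la f\ra g+\la g\ra f,\qquad\{fgf\}=(\la fg\ra+\la f\ra\la g\ra)f,$$
and $C_0^\infty(\R^2)$ is a domain.

\rem3 Without admissibility the operators do not determine the law. For $b>0$, let $\rho_b$ be the probability measure proportional to $\sum_{k\in\mathbb Z}b^{-k}e^{-k^2/2}\delta_{be^k}$. Its moments $e^{n^2/2}$ do not depend on $b$. So, on $\Phi=x\R[x]$, the Poisson fields with intensities $\rho_b$ and all their mixtures satisfy (i)--(iii) with the same products, although their laws differ.

\medskip
\noindent{\it Proof of Theorem\/} \ref{main}, {\it sufficiency}. An algebraic direct sum of domains is a domain for the independent sum, so we treat each type separately. Multiplying $K$ by $p>0$ multiplies the scalar product by $p$ and changes neither $m$ nor the products.

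For (G), both products vanish. For (P), take $\Phi=L^2\cap L^\infty$, $f\circ g=fg$, and zero triple product. For (W), take the algebra itself, or the finite matrices if $r=\infty$. Then $m(\theta)=(1-\theta)^{-1}-1$, $x\circ y=2xy$, and $Q$ is the quadratic representation.

Next, let $A$ be a commutative associative real algebra with unit, let $\tau$ be a linear functional with $\tau(1)=1$, and let $\eps=\pm1$. On $\ker\tau$ put
\begin{equation}\label{rankone}
(\xi,\eta)=-\eps\tau(\xi\eta),\qquad\xi\circ\eta=\xi\eta-\tau(\xi\eta),\qquad\{\xi\eta\xi\}=\eps(\xi,\eta)\xi.
\end{equation}
Direct differentiation shows that \eqref{var} is solved by
\begin{equation}\label{tau}
K(\theta)=-\eps\log\tau(e^\theta),\qquad m(\theta)=e^\theta/\tau(e^\theta)-1.
\end{equation}
Adding to $\theta$ a multiple of $1$ that depends linearly on $\theta$ changes only the linear term of $K$. The choice $A=L^\infty(\rho)$, $\tau=\int\cdot\,d\rho$, $\eps=-1$ gives (B).

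For the elementary fields take $\eps=1$. The algebras $\R\oplus L^\infty$ and $\C\oplus L^\infty$, with
$$\tau(\lambda,f)=(1+\rho(Y))\operatorname{Re}((1+i\gamma)\lambda)-\int f\,d\rho,$$
give \eqref{pascal} and \eqref{meixner}. For \eqref{gamma}, adjoin a unit to $\R\oplus G\oplus(L^2\cap L^\infty)$ with the product
$$(s,g,f)(s',g',f')=\Big((g,g')+\int ff'\,d\rho,\ 0,\ ff'\Big),$$
and put $\tau(s,g,f)=-s$.

Finally, consider (N). Apply the fibrewise products repeatedly to the sections in its definition. This gives a countable set of sections, measurable by Lemma~\ref{alg}. For each of them, $\sup_n|\kappa_n^z(\xi_z,\dots,\xi_z)/n!|^{1/n}$ is finite a.e. Up to a null set, $Z$ is a countable union of sets of finite measure on each of which every one of these countably many functions is bounded. Let $\Phi$ be spanned by the restrictions of our sections to the measurable subsets of these sets. It is dense, admissible, and stable under the products, and \eqref{var} follows by integration over $z$.\eop

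The rest of the paper proves necessity. Since $\phi$ is continuous on $\Ha$, we may replace $\Phi$ by a dense subspace that is stable under the products and has at most countable dimension.

\section{Splitting of a Meixner field}

Regard $R$ as a bilinear form on $\Phi\ho\Phi$. Formula \eqref{loop} for $n=2$ gives
\begin{equation}\label{pos}
|t|^2:=\|t\|^2+R(t,t)\ge0,\qquad t\in\Phi\ho\Phi.
\end{equation}
Hence $|R(t,s)|\le|t||s|+\|t\|\|s\|$.

\begin{lem}\label{bounded}
The operators $Q(a,b)$ and $D(a,b)$ are bounded on $\Ha$. Moreover, $r(a):=\limsup_{n\ \rm odd}\|a^{[n]}\|^{1/n}$ is finite, and $\|Q(a)\|\le r(a)^2$, $\|D(a,a)\|\le r(a)^2$.
\end{lem}

\pf We have $\|Ia^{\ot n}\|\le\|X(a)^n\|\le C^nn!$. So \eqref{kernel} converges for $\varphi=\psi=ta$ with small $t$. Since $\|a^{[n]}\|^2=(D(a,a)^{n-1}a,a)$, it follows that $r(a)<\infty$.

Fix $r>r(a)$ and $x,y\in\Phi$. For odd $n$, \eqref{powers} gives $|a^{[n]}\ot a^{[n]}|\le Cr^{2n}$. Therefore
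$$|(Q(a)^nx,y)|=|R(a^{[n]},a^{[n]};x,y)|\le C_{x,y}r^{2n}.$$
Taking $y=Q(a)x$, we get $\|Q(a)^kx\|\le C_xr^{2k}$. This sequence is log-convex, so $\|Q(a)x\|\le r^2\|x\|$.

The operators $D_k=D(a^{[2k-1]},a)$ are symmetric, and $D_{2k}=2D_k^2-Q(a)^{2k}$ by \eqref{powers}. For a unit vector $x\in\Phi$, the numbers $y_k=r^{-2k}(D_kx,x)$ thus satisfy $y_{2k}\ge2y_k^2-1$. They are bounded, because $(D_kx,x)=(a^{[2k-1]},\{axx\})$. This forces $|y_1|\le1$, so $\|D(a,a)\|\le r^2$.

The operators $Q(a,b)$ are bounded by polarization. Finally, $|a\ho x|^2\le(\|a\|^2+r^2)\|x\|^2$ and $(D(a,b)x,y)=R(a\ho x,b\ho y)$, so $D(a,b)$ is bounded.\eop

Let $\M$ be the algebra generated by all $Q(a,b)$ and $D(a,b)$. Let $\Phi^3$ be the span of the triple products. It is invariant under $\M$ and, by Lemma~\ref{alg}, under all $L(a)$. Introduce the symmetric and the skew operators
$$S(a,b)=D(a,b)+D(b,a)-Q(a,b),\qquad T(a,b)=D(a,b)-D(b,a).$$
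In the model \eqref{rankone}, $S(a,b)$ is the scalar $\eps(a,b)$. In general,
\begin{equation}\label{ST}
2\{abc\}=S(a,b)c+S(c,b)a,\qquad2T(a,b)c=S(c,b)a-S(c,a)b.
\end{equation}

We need one elementary observation. Suppose that a four-linear map $\Lambda(a,b;c,d)$ is symmetric in each pair and that $\Lambda(u,u;u,v)=0$ for all $u,v$. Differentiating in $u$ gives
\begin{equation}\label{trick}
\Lambda(u,u;v,v)=-2\Lambda(u,v;u,v)=\Lambda(v,v;u,u).
\end{equation}

\begin{lem}\label{commutant}
Let a bounded selfadjoint operator $B$ commute with all $S(a,b)$ and $T(a,b)$. Then $(S(a,b)x,By)=(S(x,y)a,Bb)$, the operator $B$ commutes with $\M$, and
\begin{equation}\label{weak}
(\xi\circ x,By)=(Bx,\xi\circ y),\qquad x\in\Phi^3,\quad\xi,y\in\Phi.
\end{equation}
\end{lem}

\pf Let $\Lambda(a,b;x,y)=(S(a,b)x,By)-(S(x,y)a,Bb)$. Since $(T(v,u)u,Bu)=0$, \eqref{ST} gives $\Lambda(u,u;u,v)=0$. As $\Lambda$ changes sign when the pairs are exchanged, \eqref{trick} shows that $\Lambda=0$. By \eqref{ST} again, $R_B(a,c;b,d)=(\{abc\},Bd)$ has all the symmetries of $R$. This means that $B$ commutes with all $Q(a,c)$ and $D(a,b)$.

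Put $\omega_\xi(a,c;b,d)=(\xi\circ\{abc\},Bd)-(B\{abc\},\xi\circ d)$. We must show that $\omega=0$. Since $L(\xi)\in\g$, this form equals
$$R_B(\xi\circ a,c;b,d)+R_B(a,\xi\circ c;b,d)-R_B(a,c;\xi\circ b,d)-R_B(a,c;b,\xi\circ d).$$
So it is symmetric in each pair and changes sign when the pairs are exchanged. The inclusion $L(\xi)\in\g$, read as an identity in $\xi$, and the adjoint of this identity give
$$L(Q(a)b)=2D(a,b)L(a)-Q(a)L(b)=2L(a)D(b,a)-L(b)Q(a).$$
Apply the last two operators to $x$ and take the scalar product with $Bx$. The terms with $R_B$ cancel, and we obtain
\begin{equation}\label{omega}
2\omega_a(b,x;a,x)=\omega_b(a,a;x,x).
\end{equation}
For $b=a$ the left side vanishes. Thus $\omega_a(a,a;\cdot,\cdot)=\omega_a(\cdot,\cdot;a,a)=0$. Polarizing these two identities, we get
$$2\omega_a(b,x;a,x)=-\omega_x(b,x;a,a)=\tfrac12\omega_b(x,x;a,a)=-\tfrac12\omega_b(a,a;x,x).$$
Comparison with \eqref{omega} gives $\omega=0$.\eop

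\begin{lem}\label{split}
Let $P$ be an orthogonal projection that commutes with $\M$ and has range in $\overline{\Phi^3}$. Then the restrictions of $X$ to $P\Ha$ and $(1-P)\Ha$ are independent Meixner fields with domains $P\Phi$ and $(1-P)\Phi$. The maps $P$ and $1-P$ preserve both products.
\end{lem}

\pf Consider
$$\Gamma_\theta(x,y)=\phi(\theta)\E\big[X(x)X(y)e^{iX(\theta)}\big]-\E\big[X(x)e^{iX(\theta)}\big]\E\big[X(y)e^{iX(\theta)}\big].$$
This is a bounded symmetric form in $x,y\in\Ha$. For fixed $x,y$ it is continuous in $\theta\in\Ha$, and it equals $-\phi^2\di_x\di_y\log\phi$ for $\|\theta\|<1$.

Let $\theta,x\in\Phi$ and $y\in\Ha$. Then $\Gamma_{t\theta}(x,y)$ is real analytic in $t$, with Taylor series $\phi(t\theta)^2(V(m(it\theta))x,y)$. The coefficients of $V(m(it\theta))$ are linear combinations of $1$ and of operators $L(a)$, $Q(a,b)$. By \eqref{weak}, we therefore have $\Gamma_\theta(x,Py)=\Gamma_\theta(Px,y)$ for $x\in\Phi^3$ and $\theta,y\in\Phi$. By continuity, $\Gamma_\theta(x,y)=0$ whenever $x\in P\Ha$, $y\perp P\Ha$, and $\theta\in\Ha$. Integrating twice, we get
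$$\phi(\xi)=\phi(P\xi)\,\phi((1-P)\xi)$$
for small $\xi$.

For $\xi\in\Phi$, this shows that the sum of independent copies of $X(P\xi)$ and $X((1-P)\xi)$ has an exponential moment. Then so does each summand. By analyticity the identity holds for all $\xi\in\Phi$, and by continuity for all $\xi\in\Ha$. This proves independence and admissibility.

By independence, a cumulant with one argument in $P\Ha$ does not change when $P$ is applied to the others. In particular, $(P(a\circ b),c)=\kappa_3(Pa,Pb,Pc)$, so $P(a\circ b)$ depends only on $Pa$ and $Pb$. The same holds for
$$P\{abc\}=D(a,b)Pc=Q(a,c)Pb=D(c,b)Pa.$$
Thus the products descend to $P\Phi$, and \eqref{var} holds there with the series $Pm(\theta)$. The argument for $1-P$ is the same.\eop

Let $\mathcal Y$ be the space of the trilinear maps $U\colon\Phi\times\Phi\times\Phi\to\Phi$ such that $(U(a,b,c),d)$ is totally symmetric and every operator $U_{ab}=U(a,b,\cdot)$ lies in $\g$. Our example is the \emph{discriminant}
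\begin{equation}\label{disc}
\Delta_{ab}=L(a\circ b)-2D(a,b)-2D(b,a).
\end{equation}
It belongs to $\mathcal Y$ by Lemma~\ref{alg}, since
$$(\Delta(a,b,c),d)=\kappa_4(a,b,c,d)-2\big(\{abc\}+\{bac\}+\{acb\},d\big).$$
The next lemma is the key to the classification.

\begin{lem}\label{key}
For every $U\in\mathcal Y$, the operators $U_{cd}$ commute with all $S(a,b)$.
\end{lem}

\pf For $p,q\in\Phi$, consider the skew form
$$\beta_{p,q}(x,y)=\big([S(p,p),U_{qq}]x,y\big).$$
It is quadratic in each of $p$ and $q$. A symmetric $A\in\g$ satisfies
$$AS(p,p)p=A\{ppp\}=2\{p,p,Ap\}-\{p,Ap,p\}=S(p,p)Ap.$$
Hence $\beta_{p,q}(p,\cdot)=0$.

Now fix $p$ and regard $\beta$ as a differential $2$-form in the variable $q$. It is the differential of the $1$-form $y\mapsto\frac13(U(q,q,q),S(p,p)y)$. Therefore
\begin{equation}\label{closed}
(\di_w\beta)(x,y)+(\di_x\beta)(y,w)+(\di_y\beta)(w,x)=0,
\end{equation}
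with derivatives taken in $q$. The choice $w=p$ gives $\di_p\beta=0$. By \eqref{trick}, $\beta_{p,q}=\beta_{q,p}$, and so also $\beta_{p,q}(q,\cdot)=0$.

Finally, take $w=q$ in \eqref{closed}. The first term is $2\beta(x,y)$ by homogeneity. Differentiating $\beta_{p,q}(q,\cdot)=0$ shows that each of the other two terms is $\beta(x,y)$. Thus $4\beta=0$, and the lemma follows by polarization.\eop

\begin{prop}\label{three}
We have $\Ha=\Ha_0\oplus\Ha_1\oplus\Ha_2$, where the restrictions of $X$ are independent Meixner fields with the following properties.

{\rm0)} On $\Ha_0$, the triple product is zero.

{\rm1)} On $\Ha_1$, the span of the triple products is dense, and each $S(a,b)$ commutes with $\M$.

{\rm2)} On $\Ha_2$, the span of the triple products is dense and $\Delta=0$. The operators $S(a,b)$ do not all commute on any nonzero $\M$-invariant subspace of $\Ha_2$.
\end{prop}

\pf Let $\mathcal N$ be the largest closed $\M$-invariant subspace on which all $S(a,b)$ commute. It contains $\Ha_0:=(\Phi^3)^\perp$. Put $\Ha_1=\mathcal N\ominus\Ha_0$ and $\Ha_2=\mathcal N^\perp$. Lemma~\ref{split}, applied to the projections onto $\Ha_1$, $\Ha_2$, and $\Ha_1\oplus\Ha_2$, gives the decomposition into independent Meixner fields.

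Each $T=T(a,b)$ is a skew element of $\g$, that is, an ordinary derivation of the triple product. So $[T,S(c,d)]=S(Tc,d)+S(c,Td)$. On $\mathcal N$, this selfadjoint operator commutes with $S(c,d)$. By the Kleinecke--Shirokov theorem \cite{Kleinecke}, a commutator of bounded operators that commutes with one of them is quasinilpotent. Hence $[T,S(c,d)]=0$ on $\mathcal N$, and Lemma~\ref{commutant} gives~1).

It remains to show that the values of $\Delta$ lie in $\mathcal N$. Let $J$ be the span of the values of all $U\in\mathcal Y$. For $T$ as above, the map given by $[T,U_{cd}]-U_{Tc,d}-U_{c,Td}$ again belongs to $\mathcal Y$. Thus $TJ\subset J$. By Lemma~\ref{key} and the symmetry of $U$, any two operators $S,S'$ of the form $S(a,b)$ preserve $J$ and satisfy
$$SS'U(c,d,x)=U(Sc,S'd,x)=S'SU(c,d,x).$$
By Lemma~\ref{commutant}, the projection onto $\overline J$ commutes with $\M$. Therefore $\overline J\subset\mathcal N$.\eop

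\section{Fields of rank at most one}

We begin with the spectral theorem for commutative algebras, in the form that we need.

\begin{lem}\label{PG}
Let $\mathfrak m$ be a commutative associative real algebra of at most countable dimension. Let it carry a nonnegative symmetric form such that $\la xy,w\ra=\la x,yw\ra$ and $\|x^n\|\le C_x^nn!$. Then there is an isometric linear map $x\mapsto(g_x,f_x)$ with dense range in some $G\oplus L^2(\rho)$ such that $g_{xy}=0$ and $f_{xy}=f_xf_y$. Multiplication by $x$ is essentially selfadjoint, with closure $0\oplus f_x$. If $\mathfrak m$ has a unit, then $G=0$, $f_1=1$, and $\rho$ is finite.
\end{lem}

\pf The null vectors form an ideal, which we factor out. Since $\|x^ny\|^2=\la x^{2n},y^2\ra$, Nelson's theorem applies to the multiplication operators. Let $G$ be the common kernel of their closures. Diagonalize them on $G^\perp$ as a direct integral over the nonzero linear functionals $\lambda$ on $\mathfrak m$, with respect to a measure $\nu$.

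The components satisfy $(xy)_\lambda=\lambda(x)y_\lambda=\lambda(y)x_\lambda$ a.e. So $x_\lambda=\lambda(x)v_\lambda$ for a measurable section $v$, and $v_\lambda$ spans the fibre because $\mathfrak m$ is dense. Put $f_x(\lambda)=\lambda(x)$ and $d\rho=\|v_\lambda\|^2d\nu$. The last assertion follows from $x=x\cdot1$.\eop

On $\Ha_0$, \eqref{k4} says that $\circ$ is associative. By \eqref{var}, $\kappa_n(\xi,\dots,\xi)=(\xi^{n-1},\xi)$. Admissibility gives the growth condition of Lemma~\ref{PG}, so
$$K(\xi)=\tfrac12\|g_\xi\|^2+\int(e^{f_\xi}-1-f_\xi)\,d\rho.$$
Thus the field on $\Ha_0$ is an independent sum of (G) and (P).

\begin{lem}\label{fibre}
Let $A$, $\tau$, $\eps$ be as in \eqref{rankone}, where $A$ has at most countable dimension and the form on $\ker\tau\ne0$ is positive definite. Suppose that $\tau(e^x)$ converges near zero on each finite-dimensional subspace of $A$. Then \eqref{tau} defines a field over the completion of $\ker\tau$. It is {\rm(B)} with $N=1$ if $\eps=-1$, and an elementary field if $\eps=1$.
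\end{lem}

\pf If $\eps=-1$, apply Lemma~\ref{PG} to $A$ with the form $\tau(xy)$. It gives $\tau(e^x)=\int e^{f_x}d\rho$ with $\rho(Y)=1$, as required.

Let $\eps=1$. Complete $A_\C=\C\oplus(\ker\tau)_\C$ in the norm $\|\lambda+\eta\|^2=|\lambda|^2+\|\eta\|^2$. With the form $[x,y]=-\tau(x\bar y)$, this gives a Pontryagin space $\Pi$ with one negative square.

For $\xi\in\ker\tau$ and $y\in A_\C$,
$$\|\xi^ny\|^2=-\tau(\xi^{2n}y\bar y)+2|\tau(\xi^ny)|^2.$$
Take first $y=1$, and then use the Cauchy inequality in $\Pi$. This gives $\|\xi^ny\|\le C_yC^nn!$ with $C$ independent of $y$, and similar bounds hold for $\xi^j\eta^ky$. Moreover, multiplication by $\xi$ differs from the symmetric operator $0\oplus L(\xi)$ by an operator of norm $\|\xi\|$. So the sum of the exponential series satisfies $\|e^{it\xi}y\|\le e^{\|\xi\||t|}\|y\|$ for small $t$. As in the proof of Nelson's theorem, these series extend to commuting one-parameter groups of bounded operators that preserve $[\cdot,\cdot]$.

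By Naimark's theorem \cite{Naimark}, commuting unitary operators in a Pontryagin space with one negative square have a common eigenvector $w$ with $[w,w]\le0$. Then $[1,w]\ne0$. Differentiation at $t=0$ shows that $\chi(x)=[x,w]/[1,w]$ is a character of $A_\C$. The form $[\cdot,\cdot]$ is nonnegative on $\ker\chi$, since this subspace is orthogonal to $w$.

\emph{Case $1$: $\chi$ is real on $A$.} Apply Lemma~\ref{PG} to $\mathfrak m=A\cap\ker\chi$ with $\la x,y\ra=-\tau(xy)$. Write $\xi\in\ker\tau$ as $s+x$, where $s=\chi(\xi)=-\tau(x)$ and $x\in\mathfrak m$. Then
$$\|\xi\|^2=s^2+\|g_x\|^2+\|f_x\|^2,\qquad\tau(e^\xi)=e^sF(s,g_x,f_x),$$
with $F$ as in \eqref{gamma}. If the triples $(s,g_x,f_x)$ are dense in $\R\oplus G\oplus L^2(\rho)$, we are done.

Otherwise, since the pairs $(g_x,f_x)$ are dense, there is $u\in G\oplus L^2(\rho)$ with $-\tau(x)=\la u,x\ra$ for all $x\in\mathfrak m$. Then $\la u,xy\ra=\la x,y\ra$. By essential selfadjointness, $(0\oplus f_x)u=(g_x,f_x)$ for all $x$. Hence $G=0$, $u=1$, $\rho$ is finite, and $s=\int f_x\,d\rho$. This is \eqref{pascal}.

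\emph{Case $2$: $\chi$ is not real on $A$.} Then $w$ and $\bar w$ are linearly independent nonpositive vectors. They span an invariant plane of signature $(1,1)$, whose orthogonal complement is positive definite. The $[\cdot,\cdot]$-orthogonal projection $P$ onto the plane commutes with the groups. Therefore
$$\tau=\operatorname{Re}(c\chi)-\tau_1\quad\text{on }A,\qquad\tau_1(xy)=[(1-P)x,y],$$
for some $c\in\C$. Lemma~\ref{PG}, applied to $A$ with the form $\tau_1(xy)$, gives $\tau_1(x)=\int f_x\,d\rho$ with $\rho$ finite. The homomorphism $x\mapsto(\chi(x),f_x)$ identifies the completion of $A$ with $\C\oplus L^2(\rho)$, and
$$\tau(e^x)=\operatorname{Re}\big(ce^{\chi(x)}\big)-\int e^{f_x}\,d\rho,\qquad\operatorname{Re}c=1+\rho(Y).$$
Subtracting $\operatorname{Re}\chi(x)\cdot1$ from $x$, we obtain \eqref{meixner}.\eop

\begin{prop}\label{one}
The field on $\Ha_1$ is an independent sum of a Meixner noise and at most countably many binomial fields.
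\end{prop}

\pf We work in $\Ha=\Ha_1$. Diagonalize the commuting operators $S(a,b)$:
$$\Ha=\int_Z^\oplus\Ha_z\,d\sigma(z),\qquad(S(a,b)x)_z=z(a,b)x_z.$$
Here $Z$ is the set of nonzero symmetric bilinear forms on $\Phi$. The zero form does not occur because $\Phi^3$ is dense. For a Borel set $E\subset Z$, the projection $P_E$ satisfies the assumptions of Lemmas~\ref{commutant} and~\ref{split}.

The first assertion of Lemma~\ref{commutant} gives $z(a,b)(x,y)_z=z(x,y)(a,b)_z$ a.e. Since $\Phi$ has at most countable dimension, such identities hold off a single null set. So $z$ is a nonzero multiple of $(\cdot,\cdot)_z$. Rescaling the fibres and the measure, we may assume that $z=\eps(z)(\cdot,\cdot)_z$ with $\eps(z)=\pm1$. By \eqref{ST},
$$\{aba\}_z=\eps(z)(a,b)_z\,a_z.$$

By Lemma~\ref{split}, the form $(a\circ b,P_Ec)$ is totally symmetric for each $E$. Hence so is $(a\circ b,c)_z$, and $\circ$ descends to the image $\Phi_z$ of $\Phi$ in $\Ha_z$. Define a product on $A_z=\R1\oplus\Phi_z$ by
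$$ab=a\circ b-\eps(z)(a,b)_z1,\qquad a,b\in\Phi_z.$$
It is associative, because $b\circ(a\circ c)+2\{abc\}$ is symmetric by \eqref{k4}. With $\tau(\lambda1+a)=\lambda$, we are in the situation of \eqref{rankone}. Let $K_z$ be the series \eqref{tau}, with cumulants $\kappa_n^z$. The recursion for $m$ holds fibrewise, so
\begin{equation}\label{cum}
\kappa_n(P_E\xi_1,\dots,P_E\xi_n)=\int_E\kappa_n^z(\xi_1,\dots,\xi_n)\,d\sigma(z).
\end{equation}

By independence, $X(P_E\xi)$ is a conditional expectation of $X(\xi)$. So, on a finite-dimensional subspace of $\Phi$, the exponential moments of $X(P_E\xi)$ are bounded uniformly in $E$. The Cauchy estimates and \eqref{cum} then show that the Taylor series of $K_z$ on this subspace converges absolutely in $L^1(\sigma)$ near zero. Thus Lemma~\ref{fibre} applies for a.e.\ $z$.

Let $E\subset\{\eps=-1\}$. Inequality \eqref{pos} for the field on $P_E\Ha$, with $t=(P_E\xi)^{\ot2}$, gives
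$$\int_E\|\xi\|_z^4\,d\sigma\le\Big(\int_E\|\xi\|_z^2\,d\sigma\Big)^2\le\sigma(E)\int_E\|\xi\|_z^4\,d\sigma.$$
Hence $\sigma(E)=0$ or $\sigma(E)\ge1$, and $\sigma$ is purely atomic on $\{\eps=-1\}$. For the field on an atom of mass $N$, \eqref{kernel} becomes
$$\sum_{n\ge0}\frac{t^n}{n!^2}\|I\xi^{\ot n}\|^2=(1+t\|\xi\|_z^2)^N.$$
The coefficients are nonnegative, so $N\in\N$.

On $\{\eps=1\}$ the fibres are elementary fields with domains $\Phi_z$. For $\xi\in\Phi$, the function $t\mapsto K_z(it\xi_z)$ is real analytic on $\R$ and has measurable Taylor coefficients. By analytic continuation it is measurable in $z$, and by approximation the same holds for every measurable section. So these fibres define a field of type (N).

By \eqref{cum}, the independent sum of this noise and the binomial fields has the same characteristic function as $X(\xi)$ near zero, for each $\xi\in\Phi$. By analyticity and density, the two laws coincide.\eop

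\section{Wishart fields}

It remains to treat $\Ha=\Ha_2$. The finite-dimensional facts about Jordan algebras that we use, and the Peirce multiplication rules, can be found in \cite[Chs.~III--V]{FK}.

Put $ab=\frac12a\circ b$ and $L_a=\frac12L(a)$. By \eqref{k4}, $[L(a),L(b)]=2T(a,b)$. Together with $\Delta=0$, this gives
$$D(a,b)=L_{ab}+[L_a,L_b],\qquad Q(a)=2L_a^2-L_{a^2}.$$
Since $L_a\in\g$, we have $[L_a,D(a,a)]=D(a^2,a)-D(a,a^2)$, that is, $[L_a,L_{a^2}]=0$. Thus $\Phi$ is a Jordan algebra with an invariant scalar product. From \eqref{var} and Lemma~\ref{bounded},
\begin{equation}\label{KW}
K(\theta)=\sum_{n\ge2}\frac1n(\theta^{n-1},\theta),\qquad\|L_a\|\le r(a).
\end{equation}

We next adjoin spectral idempotents. Let $\B_r$ be the closure in $\Ha$ of $\{a\in\Phi:\|L_a\|\le r\}$, and let $\B=\bigcup_r\B_r$. The formula $L_ax=L_xa$, $x\in\Phi$, extends $a\mapsto L_a$ to $\B$, and this map is strongly continuous on each $\B_r$. It is injective, because $\Phi^3$ is dense.

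For $a\in\Phi$, $r(a)$ is the largest modulus of a point in the support of the spectral measure of $L_a$ at the vector $a$. So \eqref{KW} gives $\|L_{h(a)}\|\le\max_{|t|\le r(a)}|h(t)|$ for every polynomial $h$ without constant term. Taking $h=t^2$ and polarizing, we see that $\B$ is a Jordan algebra. Inequality \eqref{pos} holds in $\B$ by continuity.

For $a\in\B_r$ and $h(t)=t\tilde h(t)$ with $\tilde h$ bounded and Borel, put $h(a)=\tilde h(L_a)a$. Bounded approximation by polynomials shows that $h(a)\in\B$, that $h\mapsto h(a)$ is multiplicative, and that $\|L_{h(a)}\|\le\sup_{[-r,r]}|h|$. Taking $\tilde h=1_{\{0\}}$, we see that $a$ has no component in $\ker L_a$. Hence every $a\in\B$ is a limit of linear combinations of its \emph{spectral idempotents} $1_E(a)$, where $E$ is bounded away from zero.

\begin{lem}\label{gap}
Every nonzero idempotent $e\in\B$ satisfies $\|e\|^2\ge\frac12$. Consequently, $\|ab\|\le\sqrt2\|a\|\|b\|$ and $\B=\Ha$.
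\end{lem}

\pf Suppose first that the Peirce space $\ker(L_e-\frac12)$ is nonzero. It is the range of the projection $4L_e(1-L_e)$, so it contains some $x\in\B\setminus\{0\}$. Put $u=h(x)$, where $h(t)=\operatorname{sgn}(t)1_{\{|t|>s\}}$ and $s>0$ is so small that $u\ne0$. Odd polynomials in $x$ lie in the same Peirce space, so $eu=\frac12u$. Also $u^3=u$.

The idempotent $c=u^2$ lies in $\ker L_e\oplus\ker(L_e-1)$. Hence $e'=ec$ is an idempotent, and $\|e'\|^2=(e',e)$ gives $\|e'\|\le\|e\|$. Since $L_u$ and $L_c$ commute, $ue'=c(ue)=\frac12u$. So $v=2e'-c$ satisfies
$$u^2=v^2=c,\qquad uv=0,\qquad cu=u,\qquad cv=v.$$
It follows that $c,u,v$ are orthogonal vectors of the same squared norm $2p$, where $p=\|e'\|^2>0$. For $t=c\ot c-u\ot u-v\ot v$, we compute $\|t\|^2=12p^2$ and $R(t,t)=-6p$. By \eqref{pos}, $p\ge\frac12$.

Now suppose that $\|e\|^2<\frac12$. We have just shown that $L_e$ is then a projection, and by the Peirce rules it commutes with all $L_a$. The same holds for the spectral idempotents of any $b\in e\B$, since their norms are at most $\|e\|$. Thus all the operators $L_a$ commute on the $\M$-invariant subspace $e\Ha$. This contradicts Proposition~\ref{three}.

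Finally, let $a\in\Phi$ and $0<s<r(a)$. The idempotent $e=1_{\{|t|>s\}}(a)$ is nonzero, and $s^2\|e\|^2\le\|a\|^2$. So $\|L_a\|\le r(a)\le\sqrt2\|a\|$.\eop

\begin{prop}\label{two}
The field on $\Ha_2$ is an independent sum of at most countably many Wishart fields.
\end{prop}

\pf By Lemma~\ref{gap}, the series \eqref{KW} converges and is continuous for $\|\theta\|<1/\sqrt2$. By analyticity and density, $\phi(\theta)=e^{K(i\theta)}$ on this ball. On a finite-dimensional simple subalgebra, the scalar product is $p\tr(xy)$, where $p$ is the squared norm of a primitive idempotent. So $K$ has the form (W) there, and Gindikin's theorem gives \eqref{wallach}.

By Lemma~\ref{gap}, every idempotent is a finite sum of primitive ones. Choose a maximal orthogonal family $(e_i)$ of primitive idempotents, indexed by positive integers. Consider the Peirce decomposition $\Ha=\bigoplus_{0\le i\le j}\Ha_{ij}$, where the index $0$ refers to the complement of the family. Spectral idempotents, maximality, and primitivity show that $\Ha_{00}=0$ and $\Ha_{ii}=\R e_i$ for $i\ge1$.

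Let $x\in\Ha_{ij}$ be nonzero, with $i<j$. Then $x^2=\alpha e_i+\beta e_j$, where we put $\alpha=0$ if $i=0$. We have $\beta\|e_j\|^2=\frac12\|x\|^2>0$. The identity $x(x^2e_j)=x^2(xe_j)$ gives $\alpha=\beta$. Hence $i\ne0$, $\|e_i\|^2=\|e_j\|^2=:p$, and
$$x^2=\frac{\|x\|^2}{2p}(e_i+e_j).$$
So $e_i$, $e_j$, and any $d$-dimensional subspace of $\Ha_{ij}$ span a simple algebra of rank two with Peirce constant $d$. By \eqref{wallach}, $\dim\Ha_{ij}\le2p<\infty$.

Join $i$ and $j$ by an edge if $\Ha_{ij}\ne0$. The connected components of this graph split $\Ha$ into orthogonal ideals, and $K$ is additive over them. Every finite connected set of $r$ indices gives a finite-dimensional simple Euclidean Jordan algebra of rank $r$. A component cannot be a single point, by Proposition~\ref{three}. Thus a finite component gives a field (W) of finite rank.

An infinite component is the closure of an increasing union of such algebras, each a corner of the next. By the Jordan--von Neumann--Wigner classification, for $r\ge4$ they are the Hermitian matrices over one of $\R$, $\C$, $\mathbb H$. The identifications can be chosen compatibly, because automorphisms of a corner extend. The closure is then the space of Hermitian Hilbert--Schmidt matrices. Since \eqref{wallach} holds for every $r$, we get $p\in\frac d2\N$.

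Finally, $\phi$ agrees near zero with the characteristic functional of the independent sum of these Wishart fields. On finite sums of Peirce spaces both are analytic, so they agree there, and hence on all of $\Ha$.\eop

Propositions~\ref{three}, \ref{one}, and~\ref{two}, together with the description of $\Ha_0$ following Lemma~\ref{PG}, complete the proof of Theorem~\ref{main}.\quad$\blacksquare$

\end{document}
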